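\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}

\begin{center}
\large\bf Degree of irrationality at a non-singular point
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
The degree of irrationality of a variety at a point is the least degree of a generically finite rational map onto the projective space that is regular at this point. We prove that this number is unbounded on the non-singular projective models of any rationally connected variety of dimension at least three. Moreover, the point can be chosen so that every non-constant function regular at it has fibres of general type and of arbitrarily large covering gonality. For rational varieties this settles the algebraic case of a question of Bogomolov and B\"ohning.

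Bibliography: 14 titles.
\end{quote}

\noindent 14E05, 14E08, 14M22

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over $\CC$. The {\it degree of irrationality} $\irr(X)$ of an $n$-dimensional variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. For a point $o\in X$ let $\irr(X,o)$ be the same minimum, taken over the maps that are regular at $o$. The two numbers are equal at a general point. On a non-singular curve or a non-singular rational surface they are equal at every point.

Bogomolov and B\"ohning \cite[Question 1.2]{BB} asked whether a compact Moishezon manifold, bimeromorphic to $\PP^n$, has for each of its points a bimeromorphic map to $\PP^n$ defined at that point. They found counterexamples, which are not algebraic. For algebraic varieties the question is whether $\irr(X)=1$ implies $\irr(X,o)=1$ at a non-singular point $o$. We show that, starting from dimension three, $\irr(X,o)$ is not bounded by any birational invariant of $X$.

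Let $V$ be a non-singular projective variety of dimension $n$ and $C\subset V$ a non-singular rational curve. An effective divisor is {\it mobile} if it belongs to a linear system without fixed components. We consider two conditions on $C$.

{\it Condition} ($a$). There is a line bundle $L$ on $V$ with $(L\cdot C)=1$.

{\it Condition} ($b$). For an ample class $H$ there is a constant $c$ such that
\begin{equation}\label{b}
(D\cdot H^{n-1})\leqslant c\,(D\cdot C)
\end{equation}
for every mobile divisor $D$. This condition does not depend on the choice of $H$.

By a {\it general fibre} of a non-constant rational function $f$ we mean a non-singular projective model of any irreducible component of the level set $\{f=t\}$, where $t\in\CC$ is general. The {\it covering gonality} of a variety is the least gonality of the (normalized) curves in a family that sweeps out a dense subset of it.

{\bf Theorem 0.1.} {\it Let $n\geqslant 3$, and let $V$ contain a non-singular rational curve satisfying the conditions $(a)$ and $(b)$. Then for every integer $\delta\geqslant 1$ there are a non-singular projective variety $X$, birational to $V$, and a point $o\in X$ with the following property: a general fibre of every non-constant function $f\in\OO_{X,o}$ is of general type, and its covering gonality is higher than $\delta$.}

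{\bf Corollary 0.1.} {\it For this pair $(X,o)$ and any variety $Y$ of dimension $n-1$, every dominant rational map $X\dashrightarrow Y\times\PP^1$ that is regular at $o$ has degree higher than $\delta$. In particular, $\irr(X,o)>\delta$.}

{\bf Proof.} Take a non-constant function on $Y$, regular at the image of $o$, and let $f$ be its pull back to $X$. A general fibre of $f$ is swept out by components of the preimages of the curves $\{y\}\times\PP^1$. Their gonality is at most the degree of the map. For the last claim use an affine chart $\mathbb A^n\subset\mathbb A^{n-1}\times\PP^1$ of $\PP^n$ containing the image of $o$. Q.E.D.

\vspace{0.3cm}
{\bf 0.2. Rationally connected varieties.} Both conditions are clearly satisfied by a line on a variety of Picard number one. Thus Theorem 0.1 applies, for instance, to every non-singular quintic threefold. Our main source of examples is the following fact.

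{\bf Proposition 0.1.} {\it Every rationally connected variety of dimension $n\geqslant 3$ has a non-singular projective model containing a non-singular rational curve that satisfies the conditions $(a)$ and $(b)$.}

It is proved in \S 3. Together with Theorem 0.1 and Corollary 0.1 it gives the next theorem.

{\bf Theorem 0.2.} {\it The conclusion of Theorem 0.1 holds for every rationally connected variety $V$ of dimension $n\geqslant 3$. Hence
$$
\sup_{(X,o)}\irr(X,o)=\infty,
$$
where $X$ runs through the non-singular projective varieties birational to $V$, and $o\in X$.}

{\bf Corollary 0.2.} {\it For all $n\geqslant 3$ and $\delta\geqslant 1$ there is a non-singular projective rational variety $X$ of dimension $n$ with a point that lies in the indeterminacy locus of every dominant map $X\dashrightarrow\PP^n$ of degree at most $\delta$. No element of a system of $n$ generators of the field $\CC(X)$ is regular at that point.}

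The last claim holds because such an element has rational fibres.

{\bf Remark 0.1.} Some assumption about rational curves is necessary. If $V$ contains none, then every birational map from a non-singular variety to $V$ is a morphism. In that case $\irr(X,o)$ is bounded by the degree of any finite morphism $V\to\PP^n$. We do not know whether the supremum in Theorem 0.2 is infinite for all uniruled varieties of dimension at least three.

{\bf Remark 0.2.} Corollary 0.2 does not follow from its three-dimensional case by taking products with lines. If a map $(f_0:\dots:f_n)$, where $f_i\in\OO_{X,o}$, has degree $\irr(X)$, then so does the map $(tf_0,\dots,tf_n)$ from $X\times\mathbb A^1$ to $\mathbb A^{n+1}$. The latter is regular along $\{o\}\times\mathbb A^1$.

\vspace{0.3cm}
{\bf 0.3. The structure of the paper.} In \S 1 we construct the point $o$. We blow up a determinantal subvariety $W\subset V$ of codimension two, which depends on a large integer $d$ and meets $C$ in many points. The curve $C$ becomes contractible, and $o$ is a point on the exceptional locus of its inverse flip. For a function $f$ regular at $o$, the pencil of level sets has a high multiplicity along $W$: up to a constant factor, at least its degree divided by $d$.

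In \S 2 we show that the members of such a pencil have a large canonical class, which proves Theorem 0.1. We differentiate the pencil until $W$ leaves the base locus. The self-intersection of the original pencil then gives a lower bound for the volume of the new linear system.

In \S 3 we prove Proposition 0.1.

\vspace{0.3cm}
{\bf 0.4. Historical remarks.} The degree of irrationality goes back to Moh and Heinzer \cite{MH}. For the covering gonality, and for the relation of both invariants to positivity of the canonical class, see \cite{BDELU}.

The study of rational varieties near a prescribed point was started by Gromov \cite[p. 885]{Gro}. He asked whether every point of a non-singular rational variety has a neighbourhood isomorphic to an open subset of $\mathbb A^n$. Corollary 0.2 implies a negative answer. It is a stronger statement, since it also excludes birational morphisms that are not local isomorphisms, maps of bounded degree, and even a single regular coordinate. The closest earlier work is \cite{BB}, where small resolutions of nodal cubic threefolds are examined. The algebraic ones turn out to have Gromov's property, and the counterexamples mentioned above are among the non-algebraic ones. The idea of looking at the exceptional locus of a small modification comes from that paper. In the positive direction, Banecki \cite{Ba} proved that every point of a non-singular rational variety has a neighbourhood which is a retract of an open subset of an affine space.

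The use of the self-intersection of a mobile system originates in \cite{IM}, see also \cite{Pu}. Differentiation of sections, followed by a B\'ezout estimate, is a familiar tool in questions of local positivity \cite{EKL,ELN}. The comparison of a negative curve with the zero section of its normal bundle follows Grauert \cite{Gra}. Our local model is the standard variation of a quotient by $\CC^*$, see \cite{Th}.

\section{Construction of the point}

In this section we carry out the first half of the proof of Theorem 0.1. The subvariety $W$ is defined and studied in Subsection 1.1. In Subsection 1.2 we blow it up and describe a neighbourhood of the strict transform of $C$. In Subsection 1.3 we define the pair $(X,o)$ and estimate the multiplicities along $W$.

\vspace{0.3cm}
{\bf 1.1. A determinantal subvariety.} Let $\mathcal I_C$ be the ideal sheaf and $N_C$ the normal bundle of $C$. Fix a very ample class $H$ such that:
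\begin{itemize}
\item the sheaves $T_V(H)$ and $\mathcal I_C(H)$ are generated by global sections;
\item $H^1(V,\OO_V(H))=0$ and the class $K_V+H$ is nef;
\item the number $h=(H\cdot C)$ is congruent to $1$ modulo $n-1$.
\end{itemize}
By the condition ($a$) one can take $H=L+(n-1)mH_0$ with $H_0$ ample and $m\gg 0$. Fix also a column $z=(z_1,\dots,z_k)^{\rm t}$ of sections generating $\mathcal I_C(H)$. Clearly $k\geqslant 2$. Repeating some of the sections, we may assume that $k\equiv 1\pmod{n-1}$.

Now let $d$ be a large integer with $d\not\equiv\deg N_C\pmod{n-1}$. Such integers exist because $n\geqslant 3$. Set
$$
\kappa=kdh.
$$
Let $\Phi$ be a general $k\times k$ matrix with entries in $H^0(V,\OO_V(dH))$. On the curve $C$ we have two maps
$$
dz\colon N_C\to\OO_C(H)^{\oplus k},\qquad
\Phi|_C\colon\OO_C((1-d)H)^{\oplus k}\to\OO_C(H)^{\oplus k},
$$
the first of which is an embedding of a subbundle.

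{\bf Lemma 1.1.} {\it The determinant of $\Phi|_C$ has $\kappa$ simple zeros. The map $N_C\to\operatorname{Coker}(\Phi|_C)$ is surjective, and its kernel is isomorphic to
$$
\bigoplus_{i=1}^{n-1}\OO_{\PP^1}(-e_i),\qquad e_i\in\{e,e+1\},\quad e_1=e,\quad e_2=e+1,
$$
for some $e\geqslant 1$.}

{\bf Proof.} Call a bundle on $\PP^1$ balanced if the degrees of its summands differ by at most one. Consider a bundle $\bigoplus\OO(a_i)$ with $a_1=\max a_i$, and a functional on one of its fibres that is non-zero on $\OO(a_1)$. After an automorphism of the bundle, the functional vanishes on the other summands. So passing to its kernel replaces $a_1$ by $a_1-1$.

Choose, one after another, $\kappa$ distinct points of $C$ and general functionals on the fibres of $\OO_C(H)^{\oplus k}$ at these points. They restrict to general functionals on the fibres of $N_C$. Their common kernel in $\OO_C(H)^{\oplus k}$ is therefore isomorphic to $\OO_C((1-d)H)^{\oplus k}$. Their common kernel in $N_C$ has colength $\kappa$ and, as $d$ is large, is balanced.

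We have found a matrix on $C$ for which the determinant has simple zeros and the map from $N_C$ to the cokernel is surjective with a balanced kernel. These conditions are open. For large $d$ every matrix on $C$ extends to $V$, so they hold for a general $\Phi$. Finally, the degree $\deg N_C-\kappa$ of the kernel is very negative and is not divisible by $n-1$. Q.E.D.

Let $W\subset V$ be the set where the $k\times(k+1)$ matrix $(z\,|\,\Phi)$ has rank less than $k$. It meets $C$ exactly at the $\kappa$ zeros of $\det\Phi|_C$. Let $q$ be one of them. Row and column operations over $\OO_{V,q}$ bring $\Phi$ to the form $\operatorname{diag}(t,1,\dots,1)$, where $t|_C$ is a local parameter. The row operations turn $z$ into another column $z'$ of generators of $\mathcal I_C$. The map $N_C\to\operatorname{Coker}(\Phi|_C)$ at $q$ is given by $dz_1'$, so that $dz_1'(q)\neq 0$. Thus there are local parameters $t,z_1',w_2,\dots,w_{n-1}$ at $q$ in which
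\begin{equation}\label{local}
C=\{z_1'=w_2=\dots=w_{n-1}=0\},\qquad W=\{t=z_1'=0\}.
\end{equation}

{\bf Proposition 1.1.} (i) {\it The set $W$ is irreducible of codimension two, and $(W\cdot H^{n-2})\geqslant d^2(H^n)$.}

(ii) {\it Let $R\to W$ be a generically finite surjective morphism from a non-singular projective variety. Let $Q\subset\Omega_V|_R$ be a line subbundle which is conormal to $W$ at the generic point. Then $Q^{-1}(-dH)$ has a non-zero section.}

{\bf Proof.} Let $y_1,\dots,y_k$ be the coordinates and $\zeta$ the hyperplane class on $\PP^{k-1}$. Consider the divisor
$$
Z=\{y_1z_1+\dots+y_kz_k=0\}\subset V\times\PP^{k-1}.
$$
Over $V\setminus C$ it is a $\PP^{k-2}$-bundle, so it is irreducible. Its singular points lie over $C$ and are given by the equation $\sum y_i\,dz_i=0$. They form a set of dimension at most $k-n+1<k$.

The columns of $\Phi$ define $k$ general divisors $\sum_i y_i\Phi_{ij}=0$ in the very ample system $|dH+\zeta|$. By Bertini's theorem they cut out on $Z$ a non-singular irreducible variety $\widehat W$ of dimension $n-2$, disjoint from $\operatorname{Sing}Z$. Its image in $V$ is $W$. By (\ref{local}) we have $\dim W=n-2$. The fibres of $\widehat W\to W$ are linear spaces, so this map is birational. Therefore
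$$
(W\cdot H^{n-2})=\left((H+\zeta)\cdot(dH+\zeta)^k\cdot H^{n-2}\right)
=\left(\binom k2d^2+kd\right)(H^n),
$$
which proves (i).

To prove (ii), we may blow up $R$ and assume that it maps to $\widehat W$. The composition $Q\to\Omega_V|_R\to\Omega_Z|_R$ is non-zero, since $Z\to V$ is smooth over $V\setminus C$ and $W\not\subset C$. Its image is conormal to $\widehat W$ at the generic point, and hence everywhere. The conormal bundle of $\widehat W$ in $Z$ is $\OO(-dH-\zeta)^{\oplus k}$. So $Q^{-1}(-dH-\zeta)$ has a non-zero section, and it remains to note that $|\zeta|$ is free. Q.E.D.

\vspace{0.3cm}
{\bf 1.2. Contraction of the curve.} Let $\mathbf P\to V$ be the bundle of lines in $\OO_V\oplus\OO_V((1-d)H)^{\oplus k}$, with fibre coordinates $(u_0:u)$, where $u=(u_1,\dots,u_k)^{\rm t}$. Consider in $\mathbf P$ the subscheme
$$
u_0z=\Phi u.
$$
It meets the section $\{u=0\}$ in a curve $C^+$, which maps isomorphically onto $C$. Over the set $\{\det\Phi\neq 0\}$ this subscheme maps isomorphically to $V$. Near the point of $C^+$ over $q\in C\cap W$, in the notation of (\ref{local}), it is given by the equations
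$$
z_1'=tu_1,\qquad z_j'=u_j\quad(j\geqslant 2),
$$
where we set $u_0=1$. So it is a chart of the blow up of $W$, with local parameters $t,u_1,w_2,\dots,w_{n-1}$. In this chart $C^+=\{u_1=w_2=\dots=w_{n-1}=0\}$, and the exceptional divisor is $\{t=0\}$.

Let $V^+$ be the component of our subscheme that contains $C^+$, and let $\pi\colon V^+\to V$ be the projection. The local description shows the following:
\begin{itemize}
\item $V^+$ is non-singular along $C^+$, and $\pi$ is birational;
\item near $C^+$ the morphism $\pi$ is the blow up of $W$, and its exceptional divisor $E_W$ satisfies $(E_W\cdot C^+)=\kappa$;
\item the normal bundle $N$ of $C^+$ in $V^+$ is the kernel from Lemma 1.1, that is, $N\cong\bigoplus\OO(-e_i)$.
\end{itemize}

The sections $u_0$ and $gu_j$, where $g\in H^0(V,\OO_V((d-1)H))$, map $\mathbf P$ onto a cone over $V\times\PP^{k-1}$. This map contracts $\{u=0\}$ to the vertex and is an isomorphism elsewhere. Restricting it to $V^+$ and taking the Stein factorization, we obtain a projective morphism
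$$
\rho\colon U^+\to U.
$$
Here $U^+$ is a non-singular neighbourhood of $C^+$ and $U$ is a normal affine variety. The morphism $\rho$ contracts $C^+$ to a point $p$ and is an isomorphism over $U\setminus\{p\}$. We shrink $U$ around $p$ whenever necessary.

Let us compare $\rho$ with a toric model. Let $\CC^*$ act on the space $\CC^{n+1}$ with coordinates $(x_0,x_1,\theta_1,\dots,\theta_{n-1})$ with the weights $(1,1,-e_1,\dots,-e_{n-1})$. Set
$$
P^+=\{x\neq 0\}/\CC^*,\qquad P=\operatorname{Spec}\CC[x,\theta]^{\CC^*}.
$$
Then $P^+$ is the total space of $N$. The projective morphism $P^+\to P$ contracts the zero section to a point $0\in P$ and is an isomorphism elsewhere.

{\bf Proposition 1.2.} {\it There is an \'etale morphism $U\to P$ such that the preimage of $0$ is $p$ and $U^+\cong U\times_PP^+$.}

{\bf Proof.} Let $\mathcal I$ be the ideal sheaf of $C^+$. The pull back of $L$, which we denote by the same letter, has degree one on $C^+$. All summands of $\mathcal I^j/\mathcal I^{j+1}=\operatorname{Sym}^jN^*$ have degree at least $je$, and $e_i\leqslant 2e$. Hence
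$$
H^1(L\otimes\mathcal I^j/\mathcal I^{j+1})=0\quad(j\geqslant 1),\qquad
H^1(L^{-e_i}\otimes\mathcal I^j/\mathcal I^{j+1})=0\quad(j\geqslant 2).
$$
By the theorem on formal functions, the sheaves $R^1\rho_*(L\otimes\mathcal I)$ and $R^1\rho_*(L^{-e_i}\otimes\mathcal I^2)$ vanish. So a basis of $H^0(C^+,L)$ lifts to sections $x_0,x_1$ of $L$ on $U^+$. In the same way, the embeddings of the summands $\OO(e_i)\subset N^*$ lift to sections $\theta_i$ of $L^{-e_i}\otimes\mathcal I$.

After shrinking $U$, the sections $x_0,x_1$ have no common zeros, and $(x,\theta)$ defines a morphism $U^+\to P^+$. It identifies $C^+$ with the zero section and is an isomorphism on conormal bundles. Therefore it identifies the formal completions along these curves. Pulling back functions, we get a morphism $U\to P$. By the theorem on formal functions, it induces an isomorphism of the completed local rings at $p$ and $0$.

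Shrinking $U$ again, we make this morphism \'etale, with $p$ the only point over $0$. The morphism $U^+\to U\times_PP^+$ is then proper, birational and bijective, and its target is non-singular. So it is an isomorphism. Q.E.D.

\vspace{0.3cm}
{\bf 1.3. The point $o$ and its local ring.} Since $e_2=e_1+1$, the function $\theta_1/\theta_2$ has weight one. Hence the non-singular $n$-dimensional variety
$$
S=\{\theta_1=\theta_2\neq 0\}\subset\CC^{n+1}
$$
is a slice for the action of $\CC^*$ on the set $\{\theta_1\theta_2\neq 0\}$. The morphism $S\to P$ sends the subvariety $B=\{x=0\}\subset S$ of codimension two to the point $0$. It embeds $S\setminus B$ as an open subset of $P\setminus\{0\}$. Set
$$
X_0=U\times_PS.
$$
This scheme is \'etale over $S$, so it is non-singular of pure dimension $n$. It contains $B_0=\{p\}\times B$ as a subvariety of codimension two, and $X_0\setminus B_0$ is an open subset of $U\setminus\{p\}$. Thus $X_0$ is irreducible and birational to $V$. Let $X$ be a non-singular projective compactification of $X_0$, and let $o$ be any point of $B_0$.

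{\bf Proposition 1.3.} {\it Let $f\in\OO_{X,o}$ be non-constant. Let $D$ and $D'$ be the divisors of its poles and zeros on $V$, and set $\mu=\min(\mult_WD,\mult_WD')$. Then}
$$
(D\cdot C)\leqslant\kappa\mu.
$$

{\bf Proof.} Let $D^+$ be the divisor of poles of $f$ on $U^+$. Near $C^+$ it equals $\pi^*D-\mu E_W$. So we have to show that $(D^+\cdot C^+)\leqslant 0$.

Let $\widetilde S\to S$ be the blow up of $B$. The points $(\lambda x,\theta)$ and $(x,\lambda^{e_1}\theta_1,\dots,\lambda^{e_{n-1}}\theta_{n-1})$ lie on the same orbit. Therefore the map $\widetilde S\dashrightarrow P^+$ is a morphism, and it maps each exceptional line isomorphically onto the zero section.

Let $\widetilde X_0\to X_0$ be the blow up of $B_0$, with the exceptional divisor $G$, and let $\ell\subset G$ be the line over $o$. By Proposition 1.2 we get a morphism $\widetilde X_0\to U^+$. It is an open embedding outside $G$ and maps $\ell$ isomorphically onto $C^+$. As $f$ is regular at $o$, the pull back of $D^+$ coincides near $\ell$ with $bG$ for some $b\geqslant 0$. Hence
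$$
(D^+\cdot C^+)=b\,(G\cdot\ell)=-b\leqslant 0.
$$
Q.E.D.

\section{The canonical class of the fibres}

In this section we finish the proof of Theorem 0.1. In Subsection 2.1 we differentiate the pencil of level sets of a function and compare the base divisors before and after. In Subsection 2.2 we bound the volume of the differentiated system from below. In Subsection 2.3 we deduce the estimates for the canonical class and the gonality.

\vspace{0.3cm}
{\bf 2.1. Differentiation of the pencil.} Fix a non-constant function $f\in\OO_{X,o}$, and let $D$ and $\mu$ be as in Proposition 1.3. By that proposition and the inequality (\ref{b}),
$$
0<(D\cdot H^{n-1})\leqslant ckh\,d\mu.
$$
In particular, $\mu\geqslant 1$. Setting $\gamma=1+ckh/(H^n)$, we get
\begin{equation}\label{degree}
((D+\mu H)\cdot H^{n-1})\leqslant\gamma\,d\mu\,(H^n).
\end{equation}
The constant $\gamma$ depends neither on $d$ nor on $f$. So we may assume that $d$ was chosen in Subsection 1.1 to satisfy
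\begin{equation}\label{d}
d>n\gamma^{n-1}(4\delta+3).
\end{equation}

For any line bundle $A$ on $V$, the sheaf of differential operators $A\to A(H)$ of order at most one is an extension of $T_V(H)$ by $\OO_V(H)$. Since $H^1(V,\OO_V(H))=0$, every section $\eta$ of $T_V(H)$ is the symbol of a global operator $\nabla_\eta\colon A\to A(H)$.

Write $f=s_1/s_0$, where $s_0,s_1\in H^0(V,\OO_V(D))$ have no common divisor of zeros, and let $\Sigma_0$ be the span of $s_0$ and $s_1$. Define the subspaces
$$
\Sigma_j\subset H^0(V,\OO_V(D+jH))
$$
inductively: $\Sigma_{j+1}$ is spanned by the images of $\Sigma_j$ under all global operators of order at most one. These include multiplication by the sections of $\OO_V(H)$.

Some section in $\Sigma_0$ has multiplicity exactly $\mu$ along $W$, and the symbols $\eta$ generate $T_V(H)$. Hence $W$ is not contained in the base locus of $\Sigma_\mu$. Take a resolution $V'\to V$ of the base ideal of $\Sigma_\mu$ which is an isomorphism outside the base locus. Let $W'\subset V'$ be the strict transform of $W$, and let $M'$ be the class of the free part of $\Sigma_\mu$.

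Let $\widetilde V\to V'$ be a further resolution, on which $f$ becomes a morphism to $\PP^1$, and let $M$ be the class of a fibre of that morphism. We use the same symbols for divisorial classes and their pull backs. On $\widetilde V$ we have
$$
M=D-\sum_E(\ord_E\Sigma_0)E,\qquad
M'=D+\mu H-\sum_E(\ord_E\Sigma_\mu)E,
$$
where $E$ runs through all prime divisors.

{\bf Proposition 2.1.} {\it The class $M+\mu H+2\mu(K_{\widetilde V}-K_V)-M'$ is effective.}

{\bf Proof.} Let $a(E)$ be the discrepancy of $E$ with respect to $V$. It is enough to check that
\begin{equation}\label{ord}
\ord_E\Sigma_\mu\geqslant\ord_E\Sigma_0-2\mu\,a(E).
\end{equation}
If $E$ is not exceptional over $V$, the right hand side is zero. Let $E$ be exceptional, so that $a(E)\geqslant 1$. By Cramer's rule, a regular local vector field on $V$ lifts to $\widetilde V$ with a pole of order at most $a(E)$ along $E$. A regular vector field on $\widetilde V$ lowers $\ord_E$ by at most one. So each of our operators lowers $\ord_E$ by at most $a(E)+1\leqslant 2a(E)$, and (\ref{ord}) follows. Q.E.D.

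\vspace{0.3cm}
{\bf 2.2. The self-intersection.} We begin with the degree of $M'$ on $W'$.

{\bf Lemma 2.1.} $({M'}^{\,n-2}\cdot W')\geqslant\mu^{n-2}d^n(H^n)$.

{\bf Proof.} Take $s\in\Sigma_0$ with $\mult_Ws=\mu$. At every point of $W$ the derivatives of $s$ of order less than $\mu$ vanish. So its $\mu$-th differential $\tau$ is a well defined symmetric $\mu$-linear form on $T_V|_W$ with values in $\OO_W(D)$, and
\begin{equation}\label{symbol}
(\nabla_{\eta_1}\cdots\nabla_{\eta_\mu}s)|_W=\tau(\eta_1,\dots,\eta_\mu).
\end{equation}

At the generic point of $W$ the form $\tau$ is a non-zero element of the $\mu$-th symmetric power of the conormal space. That space is two-dimensional, so $\tau$ splits into linear factors over a finite extension of $\CC(W)$. Choose a non-singular projective model $R$ of this extension which maps to $W'$ and on which the factors define line subbundles
$$
Q_1,\dots,Q_\mu\subset\Omega_V|_R.
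$$

Their symmetric product gives a homomorphism
$$
T_V(H)^{\otimes\mu}|_R\to\bigotimes_{i=1}^{\mu}Q_i^{-1}(H).
$$
It is surjective, because a product of non-zero linear forms is non-zero. It has the same kernel as the homomorphism $\tau\colon T_V(H)^{\otimes\mu}|_R\to\OO_R(D+\mu H)$: both kernels are saturated, and they agree at the generic point. So the sections (\ref{symbol}) generate a subsheaf of $\OO_R(D+\mu H)$ isomorphic to $\bigotimes Q_i^{-1}(H)$.

This subsheaf is contained in the one generated by $\Sigma_\mu$, which is isomorphic to $\OO_R(M')$. By Proposition 1.1, (ii), the class $M'-\mu dH$ is therefore effective on $R$. Both $M'$ and $H$ are nef, so that
$$
({M'}^{\,n-2}\cdot W')\geqslant(\mu d)^{n-2}(H^{n-2}\cdot W).
$$
Now apply Proposition 1.1, (i). Q.E.D.

{\bf Proposition 2.2.} $({M'}^{\,n})\geqslant(d\mu)^n(H^n)$.

{\bf Proof.} Take a section $g$ of $\OO_V(H)$ which does not vanish on $W$. The sections $s_0g^\mu$ and $s_1g^\mu$ belong to $\Sigma_\mu$ and give divisors $D_0,D_1\in|M'|$ on $V'$. Near the generic point of $W'$ they coincide with the divisors of $s_0$ and $s_1$. So $W'$ is an irreducible component of $D_0\cap D_1$, and both divisors have multiplicity at least $\mu$ along it.

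General members $D_2,\dots,D_{n-1}$ of the free system $|M'|$ cut $W'$ in $({M'}^{\,n-2}\cdot W')$ distinct points, none of which lies on another component of $D_0\cap D_1$. Each of them is an isolated point of $D_0\cap\dots\cap D_{n-1}$, with the local intersection number at least $\mu^2$.

For $n$ members of a free linear system, the sum of the local intersection numbers at the isolated points does not exceed the top self-intersection number. Indeed, the other components contribute non-negatively \cite[\S 12.2]{Fu}. Thus
$$
({M'}^{\,n})\geqslant\mu^2({M'}^{\,n-2}\cdot W'),
$$
and Lemma 2.1 completes the proof. Q.E.D.

\vspace{0.3cm}
{\bf 2.3. End of the proof of Theorem 0.1.} We use two standard facts about nef classes $A$ and $A'$ on an $n$-dimensional projective variety. First, the sequence $(A^j\cdot{A'}^{\,n-j})$ is log concave \cite[\S 1.6]{La}. Second, by Siu's criterion \cite[Theorem 2.2.15]{La}, the class $A-A'$ is big if $(A^n)>n(A^{n-1}\cdot A')$.

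By (\ref{degree}) we have $(M'\cdot H^{n-1})\leqslant\gamma d\mu\,(H^n)$. The log concavity gives
$$
({M'}^{\,n-1}\cdot H)\leqslant(\gamma d\mu)^{n-1}(H^n).
$$
Combining this with Proposition 2.2 and the inequality (\ref{d}), we obtain
$$
({M'}^{\,n})>n(4\delta+3)\mu\,({M'}^{\,n-1}\cdot H).
$$
So the class $M'-(4\delta+3)\mu H$ is big. Add to it the effective class of Proposition 2.1 and the nef class $2\mu(K_V+H)$. We conclude that the class
$$
M+2\mu(K_{\widetilde V}-2\delta H)
$$
is big on $\widetilde V$.

Let $F$ be a component of a general fibre of $f\colon\widetilde V\to\PP^1$. A big class remains big on $F$. Moreover, $M|_F=0$ and $K_{\widetilde V}|_F=K_F$. Hence
\begin{equation}\label{big}
K_F-2\delta H\quad\mbox{is big}.
\end{equation}
In particular, $F$ is of general type.

Let $\Gamma$ be the normalization of a general curve in a family sweeping out $F$. Denote its genus by $g(\Gamma)$ and its gonality by $r$. The curve $\Gamma$ maps birationally onto a curve of degree $m=(H\cdot\Gamma)$ in $V$. Pass to a subfamily whose total space is generically finite over $F$. The ramification formula and (\ref{big}) give
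$$
2g(\Gamma)-2\geqslant(K_F\cdot\Gamma)>2\delta m.
$$

On the other hand, fix a map $\Gamma\to\PP^1$ of degree $r$. A general pencil in $|H|$ defines a map $\Gamma\to\PP^1$ of degree $m$ which separates the points in a general fibre of the first map. So $\Gamma$ is birational to a curve of bidegree $(r,m)$ on $\PP^1\times\PP^1$, and
$$
g(\Gamma)\leqslant(r-1)(m-1).
$$
The last two inequalities imply that $r>\delta$. Theorem 0.1 is proved.

\section{Curves on rationally connected varieties}

In this section we prove Proposition 0.1. The curve is constructed in Subsection 3.1, where the condition ($a$) is also checked. In Subsection 3.2 we verify the condition ($b$) by comparing volumes.

\vspace{0.3cm}
{\bf 3.1. Choice of the curve.} Let $V_0$ be a non-singular projective rationally connected variety of dimension $n\geqslant 3$. There is a morphism $\PP^1\to V_0$ along which the tangent bundle is ample \cite[IV.3]{Ko}. Composing it with a double cover of $\PP^1$, we may assume that all summands of the pull back of $T_{V_0}$ have degree at least two. A general deformation keeps this property and, since $n\geqslant 3$, is an embedding \cite[II.3.14]{Ko}. Let $C_0$ be its image. All summands of $N_{C_0}$ have degree at least two.

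Let $V\to V_0$ be the blow up of a point of $C_0$, and let $C$ be the strict transform of $C_0$. The exceptional divisor has degree one on $C$, so the condition ($a$) holds. The bundle $N_C\cong N_{C_0}(-1)$ is ample, and hence so is $T_V|_C$.

\vspace{0.3cm}
{\bf 3.2. End of the proof of Proposition 0.1.} Fix a point $q\in C$. As $T_V|_C$ is ample, the deformations of $C$ through $q$ sweep out a dense subset of $V$ \cite[II.3]{Ko}. Therefore $\mult_q\Delta\leqslant(\Delta\cdot C)$ for every effective divisor $\Delta$. So a section of $\OO_V(\Delta)$ is determined by its jet of order $(\Delta\cdot C)$ at $q$. Applying this to the multiples of a big class $A$, we get
$$
\vol(A)\leqslant(A\cdot C)^n.
$$

Let $H$ be ample and $D$ mobile. Let $M$ be the free part of $|D|$ on a resolution of its base ideal. Since there are no fixed components, $(M\cdot H^{n-1})=(D\cdot H^{n-1})$. For any rational number $s>(D\cdot C)\geqslant 0$ we have
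$$
ns^{n-1}(D\cdot H^{n-1})\leqslant\left((M+sH)^n\right)\leqslant\vol(D+sH)\leqslant s^n\left(1+(H\cdot C)\right)^n.
$$
Dividing by $ns^{n-1}$ and letting $s$ tend to $(D\cdot C)$, we obtain the inequality (\ref{b}) with $c=\frac1n(1+(H\cdot C))^n$. This proves Proposition 0.1, and with it Theorem 0.2.

\end{document}
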